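\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmb}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarkb}{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bchi}{\overline{\chi}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}

\title[Mean-Field Exponents from Volume Growth]{Exponential or Stretched-Exponential Growth Forces Mean-Field Percolation Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
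We show that on every quasi-transitive graph of exponential growth, the cluster of a given vertex in critical bond percolation has at least $n$ vertices with probability $n^{-1/2+o(1)}$. The exponents of the susceptibility and of the percolation probability take their mean-field values as well. The same holds whenever balls grow faster than $r^{C\log\log r}$ for every $C$. The result is new for amenable graphs. Its proof rests on an approximate triangle inequality for pairs of distinct clusters, which is valid on arbitrary graphs.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a connected, locally finite graph. \textbf{Bernoulli bond percolation} with parameter $p$, whose law we denote by $\P_p$, declares the edges of $G$ open independently with probability $p$. The \textbf{cluster} $K_v$ of a vertex $v$ is the set of vertices joined to $v$ by open paths, and the \textbf{susceptibility} is $\chi_v(p)=\E_p|K_v|$. The \textbf{critical probability} $p_c$ is the infimum of those $p$ at which infinite clusters appear. On a regular tree of degree at least three,
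\begin{equation}\label{eq:tree}
\P_{p_c}(|K_v|\geq n)\asymp n^{-1/2},\qquad \chi_v(p_c-\eps)\asymp\eps^{-1},\qquad \P_{p_c+\eps}(|K_v|=\infty)\asymp\eps,
\end{equation}
and the exponents appearing here are called \textbf{mean-field}. The usual route to \eqref{eq:tree} on other graphs is the triangle condition \cite{AN,BA}, which Hara and Slade \cite{HS} verified on $\Z^d$ for large $d$. It is conjectured that growth of dimension at least seven is enough for this behaviour on any transitive graph; see \cite{HutNonuni,HutL2}.

We consider \textbf{quasi-transitive} graphs, whose vertices fall into finitely many orbits under $\operatorname{Aut}(G)$. Benjamini and Schramm \cite{BS} conjectured that such a graph has no infinite cluster at $p_c$ if $p_c<1$. Building on \cite{BLPS,Timar}, Hutchcroft \cite{Hut16} proved this for graphs of exponential growth, and Hermon and Hutchcroft \cite{HH} treated certain graphs of intermediate growth. The case of $\Z^d$ was settled in 2026 through the reduction of Kozma and Nitzan \cite{KN,Leder}, and a preprint of OpenAI \cite{OAIcrit} proves the conjecture for bond percolation in general.

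Much less is known about the size of the finite critical clusters. The estimates \eqref{eq:tree} were proved for nonunimodular graphs by Hutchcroft \cite{HutNonuni}, and for all \emph{nonamenable} quasi-transitive graphs in a second preprint of OpenAI \cite{OAInonuni}. For general \emph{amenable} transitive graphs of exponential growth, the best bound we know of is Hutchcroft's \cite{HutLoc}. It states that $\P_{p_c}(|K_v|\geq n)\leq Cn^{-a}$ for a small $a>0$ depending on the degree and the growth rate. In this paper we determine all three exponents from a lower bound on growth alone. We write $B(x,r)$ for the ball of radius $r$ around $x$.

\begin{thm}\label{thm:main}
Let $G$ be a quasi-transitive graph such that
\begin{equation}\label{eq:growth}
\lim_{r\to\infty}\frac{\log|B(x,r)|}{\log r\,\log\log r}=\infty .
\end{equation}
Then $p_c<1$, and for every vertex $v$ we have, as $n\to\infty$ and $\eps\downarrow0$,
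\[
\P_{p_c}(|K_v|\geq n)=n^{-1/2+o(1)},\quad \chi_v(p_c-\eps)=\eps^{-1+o(1)},\quad \P_{p_c+\eps}(|K_v|=\infty)=\eps^{1+o(1)}.
\]
If $|B(x,r)|\geq\exp(r^c)$ for some $c>0$ and all large $r$, and in particular if $G$ has exponential growth, then the factors $n^{o(1)}$ and $\eps^{o(1)}$ may be replaced by $\exp[O((\log\log n)^2)]$ and $\exp[O((\log\log\eps^{-1})^2)]$.
\end{thm}

The theorem applies, for example, to every Cayley graph of the lamplighter group, of a solvable group of exponential growth, or of the first Grigorchuk group. The assertion $p_c<1$ is already known \cite{DGRSY}, and comes out of the proof at no cost. We also identify exactly which moments of the critical cluster are finite.

\begin{corollary}\label{cor:moments}
Let $G$ be a quasi-transitive graph satisfying \eqref{eq:growth}, and let $a>0$. Then $\E_{p_c}|K_v|^a<\infty$ if and only if $a<1/2$.
\end{corollary}

We deduce Theorem~\ref{thm:main} from an inequality that involves neither symmetry nor growth. Write $x\con y$ for the event $y\in K_x$, and define
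\[
D_p(x,y)=\E_p\bigl[|K_x|\,|K_y|\,\one(x\ncon y)\bigr].
\]
For neighbouring $x$ and $y$ this quantity governs the derivative of the susceptibility, while for distant $x$ and $y$ it is easy to bound from below. Our second theorem lets us pass from one case to the other.

\begin{thm}\label{thm:triangle}
There is a universal constant $C$ with the following property. Let $G$ be a locally finite graph, let $p\in(0,1)$, and suppose that $\chi_v(p)\leq\bchi<\infty$ for every $v$. Then
\[
\chi_z(p)\,D_p(x,y)\leq C\,\bchi\,(1+\log\bchi)^5\,\bigl[D_p(x,z)+D_p(z,y)\bigr]
\]
for all vertices $x$, $y$ and $z$.
\end{thm}

The closest earlier result is the middle-box inequality of Wu and Yang \cite{WY}, a triangle inequality for the probability that two sets meet distinct large clusters. When the middle set is a single vertex $z$, their argument gives a constant of order $1/\P_p(K_z\text{ is large})$. Near $p_c$ this is a power of the scale, whereas our loss is polylogarithmic. The idea of bisecting a path repeatedly to bring two large clusters together is used in both \cite{OAIcrit} and \cite{WY}. Martingales of conditional connection probabilities along an exploration, our main tool, also appear in \cite{OAIcrit}.

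\begin{remarkb}
We do not prove the triangle condition, nor the up-to-constants estimates \eqref{eq:tree}, and we treat only bond percolation. The factor $\log\log r$ in \eqref{eq:growth} comes from the logarithms in Theorem~\ref{thm:triangle}; without them, superpolynomial growth would suffice. Grigorchuk's gap conjecture \cite{Grig} predicts that every Cayley graph of superpolynomial growth satisfies \eqref{eq:growth}.
\end{remarkb}

\section{Proof}

We use the Harris and BK inequalities and Russo's formula freely; see \cite{Grimmett}. We also use the tree-graph inequalities of Aizenman and Newman \cite{AN}: if $\chi_v(p)\leq\bchi$ for all $v$, then
\begin{equation}\label{eq:treegraph}
\E_p|K_v|^2\leq\bchi^3\qquad\text{and}\qquad\E_p|K_v|^3\leq3\bchi^5 .
\end{equation}

\subsection{Critical exponents}

We need the following three known results.

\begin{thmb}[Sharpness \cite{AB,AV}; see also \cite{DCT}]
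Let $G$ be an infinite quasi-transitive graph and let $v\in V$. Then $\chi_v(p)<\infty$ for $p<p_c$. If $p_c<1$, there is $c>0$ such that $\P_{p_c+\eps}(|K_v|=\infty)\geq c\eps$ for all small $\eps>0$.
\end{thmb}

\begin{thmb}[Mass-transport principle {\cite[Section 8.2]{LP}}]
Let $G$ be a unimodular quasi-transitive graph with orbit representatives $o_1,\dots,o_k$. There are positive weights $\alpha_i$ summing to one such that $\sum_i\alpha_i\sum_vf(o_i,v)=\sum_i\alpha_i\sum_vf(v,o_i)$ for every $f:V^2\to[0,\infty]$ that is invariant under the diagonal action of $\operatorname{Aut}(G)$.
\end{thmb}

\begin{thmb}[Hutchcroft \cite{HutNonuni}]
Let $G$ be a nonunimodular quasi-transitive graph. Then $p_c<1$, and $\chi_v(p_c-\eps)\asymp\eps^{-1}$ as $\eps\downarrow0$.
\end{thmb}

To move between values of $p$ we use the relative entropy method of Dewan and Muirhead \cite{DM}, as applied to cluster volumes in \cite{HutTri}. We include the short argument.

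\begin{lem}\label{lem:entropy}
If $G$ has degrees at most $\Delta$, then for all $p,q\in(0,1)$ and $n\geq1$,
\[
\P_q(|K_v|\geq n)\leq2\P_p(|K_v|\geq n)+\frac{2\Delta(p-q)^2}{q(1-q)}\,\E_p\bigl[|K_v|\wedge n\bigr].
\]
\end{lem}

\begin{proof}
Reveal $K_v$ one edge at a time, stopping when it is complete or $n$ vertices have been found. At most $\Delta(|K_v|\wedge n)$ edges are tested. Let $\nu_p$ and $\nu_q$ be the laws of the sequence of answers. By the chain rule, the relative entropy of $\nu_p$ with respect to $\nu_q$ is at most $\Delta\E_p[|K_v|\wedge n](p-q)^2/(q(1-q))$. Relative entropy dominates $\sum(\sqrt{\nu_p}-\sqrt{\nu_q})^2$, and hence dominates $(\sqrt{\nu_p(A)}-\sqrt{\nu_q(A)})^2$ for every event $A$. Take $A=\{|K_v|\geq n\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Theorem~\ref{thm:triangle}]
In general, let $L(t)=t^\eta$, where $\eta\in(0,1/4]$ is arbitrary. Under the stretched-exponential hypothesis, instead let $L(t)=\exp[A(\log\log(t+e))^2]$, where $A$ is a large constant depending on $G$. Positive constants $c,C$ may depend on $G$ and $L$. In both cases $L$ is increasing on $[1,\infty)$ and $L(st)\leq Cs^{1/4}L(t)$ for $s,t\geq1$. The main step is to show that $p_c<1$ and
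\begin{equation}\label{eq:chibound}
\chi_v(p_c-\eps)\leq C\eps^{-1}L(\eps^{-2})\qquad\text{for all small }\eps>0 .
\end{equation}
By Hutchcroft's theorem we may assume for this step that $G$ is unimodular.

Let $p\in[p_c/2,p_c)$, and put $\bchi=\max_v\chi_v(p)$ and $\chi=\chi(p)=\sum_i\alpha_i\chi_{o_i}(p)$. Harris's inequality gives $\chi_u(p)\geq p^{d(u,v)}\chi_v(p)$. Since $p_c>0$ and $G$ is quasi-transitive, it follows that $\chi_u(p)\geq c\bchi$ for all $u$. Let $\delta(r)=\max\{D_p(x,y):d(x,y)\leq r\}$. Applying Theorem~\ref{thm:triangle} with $z$ a midpoint of a geodesic gives
\begin{equation}\label{eq:doubling}
\delta(2r)\leq C(1+\log\bchi)^5\,\delta(r)\qquad\text{for every integer }r\geq1 .
\end{equation}

Let $R\geq2$ be least such that every ball of radius $R$ has at least $6\bchi^5$ vertices, and fix $x$. By \eqref{eq:treegraph} we have $\sum_y\E_p[|K_x|^2\one(x\con y)]\leq3\bchi^5$, so some $y\in B(x,R)$ contributes at most $1/2$ to this sum. For this $y$, Harris's inequality gives
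\[
D_p(x,y)=\E_p\bigl[|K_x||K_y|\bigr]-\E_p\bigl[|K_x|^2\one(x\con y)\bigr]\geq\chi_x(p)\chi_y(p)-\tfrac12\geq\tfrac12\chi_x(p)\chi_y(p).
\]
Thus $\delta(R)\geq c\chi^2$. As $\bchi\to\infty$, hypothesis \eqref{eq:growth} gives $\log R=o(\log\bchi/\log\log\bchi)$, and the stretched-exponential hypothesis gives $\log R=O(\log\log\bchi)$. In either case, using \eqref{eq:doubling} a total of $\lceil\log_2R\rceil$ times yields
\[
\delta(1)\geq c\chi^2/L(\chi).
\]

By Russo's formula and Fatou's lemma, the lower right derivative of $\chi_v$ at $p$ is at least
\[
\frac1{1-p}\sum_u\sum_{w\sim u}\E_p\bigl[\one(v\in K_u)\,|K_w|\,\one(u\ncon w)\bigr].
\]
We apply the mass-transport principle in the variables $v$ and $u$. At each point of differentiability of the increasing function $\chi$, this gives
\[
\chi'(p)\geq\frac1{1-p}\sum_i\alpha_i\sum_{w\sim o_i}D_p(o_i,w)\geq\frac{c\,\delta(1)}{1-p}\geq\frac{c\,\chi^2}{(1-p)L(\chi)} .
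\]
Let $\Psi(t)=\int_t^\infty L(s)s^{-2}\,ds\leq CL(t)/t$. The function $\Psi(\chi(p))$ is nonnegative and decreasing, and its derivative is at most $-c/(1-p)$ almost everywhere on $[p_c/2,p_c)$. Hence
\[
\int_p^{p_c}\frac{dq}{1-q}\leq\frac{CL(\chi(p))}{\chi(p)} .
\]
This forces $p_c<1$. At $p=p_c-\eps$ it gives $\chi\leq C\eps^{-1}L(\chi)$. Since $L(\chi)\leq C\chi^{1/4}$, we get $\chi\leq C\eps^{-2}$, and substituting this back proves \eqref{eq:chibound}.

The rest of the proof does not use unimodularity. Lemma~\ref{lem:entropy} and Markov's inequality show that, for small $\eps$ and all $n$,
\[
\P_{p_c+\eps}(|K_v|\geq n)\leq C(n^{-1}+\eps^2)\,\chi_v(p_c-\eps).
\]
Letting $n\to\infty$, and using sharpness and \eqref{eq:chibound}, we obtain
\[
c\eps\leq\P_{p_c+\eps}(|K_v|=\infty)\leq C\eps^2\chi_v(p_c-\eps)\leq C\eps L(\eps^{-2}).
\]
This proves the second and third estimates of the theorem. Taking $\eps=n^{-1/2}$ instead gives $\P_{p_c}(|K_v|\geq n)\leq Cn^{-1/2}L(n)$, and therefore $m_n:=\E_{p_c}[|K_v|\wedge n]\leq Cn^{1/2}L(n)$. Finally, Lemma~\ref{lem:entropy} with $p=p_c$ and $q=p_c+\eps$ gives $c\eps\leq2\P_{p_c}(|K_v|\geq n)+C\eps^2m_n$. Choosing $\eps$ to be a small multiple of $1/m_n$, we get
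\begin{equation}\label{eq:lower}
\P_{p_c}(|K_v|\geq n)\geq c/m_n\geq cn^{-1/2}/L(n),
\end{equation}
which completes the first estimate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moments}]
Finiteness for $a<1/2$ follows from Theorem~\ref{thm:main}. By \eqref{eq:lower} we have $m_n^2-m_{n-1}^2\geq m_n(m_n-m_{n-1})\geq c$, so $m_n\geq\sqrt{cn}$. If $\E_{p_c}|K_v|^{1/2}$ were finite, dominated convergence would give $m_n/\sqrt n\to0$.
\end{proof}

\subsection{Explorations and potentials}

It remains to prove Theorem~\ref{thm:triangle}. By exhaustion, \eqref{eq:treegraph} and dominated convergence, we may assume from now on that $G$ is \emph{finite}. We drop $p$ from the notation and put
\[
\ell=1+\log\bchi,\qquad\sigma^2=p(1-p).
\]

The plan is to condition on $K_x$ and $K_y$ and explore $K_z$, tracking the size that $K_z$ would be expected to reach in the absence of the other two clusters. This quantity starts at $\chi_z$ and loses value whenever the exploration runs into $K_x$ or $K_y$. We show that the loss due to $K_x$ can be substantial only if $D(z,y)$ is, and symmetrically for $K_y$. This subsection contains the estimates needed.

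For $\Gamma\subseteq E$, let $\P_\Gamma$ be percolation on $\Gamma$, with all other edges closed. For $S\subseteq V$, let $K_S=\bigcup_{v\in S}K_v$, and define the \textbf{potential}
\[
\Phi(S,\Gamma)=\E_\Gamma|K_S| .
\]
It is increasing in both arguments, $\Phi(S,\Gamma)\geq|S|$, and $\Phi(\{v\},\Gamma)\leq\bchi$.

Fix an ordering of $E$. A \textbf{state} is a pair $(S,Q)$ with $\emptyset\neq S\subseteq V$ and $Q\subseteq E$. The \textbf{exploration} of a configuration from a state $(S_0,Q_0)$ proceeds as follows. At step $t\geq0$, let $e_t$ be the first edge outside $Q_t$ with exactly one endpoint in $S_t$, and let $w_t$ be its other endpoint. We test $e_t$, and write $\omega_t=1$ if it is open and $\omega_t=0$ otherwise. If it is open we add $w_t$ to $S_t$, and if it is closed we add $e_t$ to $Q_t$. When there is no such edge the exploration has \textbf{finished}, and we write $S_\infty$ for its final vertex set. All processes are frozen from then on, and sums over $t$ run over the steps actually taken. The exploration from a vertex $v$ starts at $(\{v\},\emptyset)$ and has $S_\infty=K_v$.

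When the configuration has law $\P_\Gamma$ we speak of a \textbf{$\Gamma$-exploration}. Let $\cF_t$ be generated by the answers before step $t$. Step $t$ is \textbf{free} if $e_t\in\Gamma$, and \textbf{forced} otherwise. No edge is tested twice, so, given $\cF_t$, the answer $\omega_t$ is Bernoulli$(p)$ at a free step. It is zero at a forced step.

Given a $\Gamma$-exploration and an edge set $\Pi\supseteq\Gamma$, define
\[
F_t=\Phi(S_t,\Pi\setminus Q_t),\qquad f_t=\one(e_t\in\Pi)\,\E_{\Pi\setminus(Q_t\cup\{e_t\})}\bigl[|K_{w_t}|\,\one(w_t\ncon S_t)\bigr]\in[0,\bchi].
\]
If $e_t\in\Pi$, then $f_t$ is the difference between the values of $F_{t+1}$ for an open and a closed answer, and $F_t$ is the average of these values with weights $p$ and $1-p$. If $e_t\notin\Pi$, the step is forced and $F$ does not change. So at every step
\begin{equation}\label{eq:increment}
F_{t+1}-F_t=f_t(\omega_t-p).
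\end{equation}
Consequently $F$ is a supermartingale and $F+A$ is a martingale, where
\[
A_t=\sum_{s<t,\ s\text{ forced}}pf_s .
\]
We write $U_t$ and $u_t$ for $F_t$ and $f_t$ in the special case $\Pi=\Gamma$. Then $u_t=0$ at forced steps, and $U_t=\E[|S_\infty|\mid\cF_t]$ is a martingale.

Part (ii) of the next lemma uses a standard martingale argument; see Garsia \cite{Garsia}.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(i)] The process $F_t^2-\bchi^2|S_t|$ is a supermartingale, and $\E F_T^2\leq F_0^2+\bchi^2F_0$ for every stopping time $T$.
\item[(ii)] Let $b_t\geq0$ be $\cF_t$-measurable, and suppose that $\E[\sum_{t\geq s}b_t\mid\cF_s]\leq\lambda$ for all $s$. Then $\E[|S_\infty|\sum_tb_t]\leq3\ell\lambda U_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) At a free step, $F^2$ increases in conditional mean by $\sigma^2f_t^2\leq p\bchi^2$, while $|S|$ increases in conditional mean by $p$. At a forced step, $F$ does not increase and $S$ does not change. The bound follows because $\E|S_T|\leq\E F_T\leq F_0$.

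(ii) Let $U^*_t=\max_{s\leq t}U_s$, with $U^*_{-1}=0$. Optional stopping and (i) give
\[
\P(U^*_\infty\geq r)\leq\min\bigl\{1,\ U_0/r,\ U_0(U_0+\bchi^2)/r^2\bigr\}.
\]
Integrating and using $U_0\geq1$, we get $\E U^*_\infty\leq U_0(2+\log(1+\bchi^2))\leq3\ell U_0$. Moreover,
\[
\E\Bigl[|S_\infty|\sum_tb_t\Bigr]=\E\sum_tU_tb_t\leq\E\sum_s(U^*_s-U^*_{s-1})\sum_{t\geq s}b_t\leq\lambda\,\E U^*_\infty. \qedhere
\]
\end{proof}

\begin{lem}\label{lem:fu}
Let $\lambda\geq\bchi$, and let $T$ be the first time at which $F_t\geq\lambda$ or the exploration has finished. Then
\[
\E\sum_{t<T}\sigma^2f_tu_t\leq5\ell\lambda U_0 .
\]
\end{lem}

\begin{proof}
We may assume that $F_0<\lambda$, so that $F_T\leq\lambda+\bchi\leq2\lambda$. The left side is the covariance at time $T$ of the martingales $F+A$ and $U$. It is therefore at most
\[
\E[(F_T+A_T)U_T]\leq2\lambda U_0+\E\bigl[|S_\infty|A_T\bigr].
\]
The increment $A_{t+1}-A_t$ is $\cF_t$-measurable, and $\E[A_T-A_s\mid\cF_s]\leq F_s<\lambda$ on $\{s<T\}$. So Lemma~\ref{lem:basic}(ii) bounds the last term by $3\ell\lambda U_0$.
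\end{proof}

The next lemma says that the steps which matter for $F$ are mostly different from those which matter for reaching a set of much smaller potential.

\begin{lem}\label{lem:fh}
Let $X\subseteq V$ and $\bchi\leq\mu\leq\lambda$. Suppose that $\Phi(X,\Pi)\leq\mu$ and $F_0\leq\lambda$, and put
\[
h_t=\one(e_t\in\Gamma)\,\P_{\Gamma\setminus(Q_t\cup\{e_t\})}(w_t\con X,\ S_t\ncon X).
\]
Then
\[
\E\sum_t\sigma^2f_th_t\leq7\mu^{1/3}\lambda^{2/3}.
\]
\end{lem}

\begin{proof}
Let $T$ be the finishing time and let $I=\one(S_\infty\cap X\neq\emptyset)$. The martingale $\E[I\mid\cF_t]$ has increments $h_t(\omega_t-p)$, so $\E\sum_t\sigma^2h_t^2\leq1$. Let $\eps=(\mu/\lambda)^{1/3}\leq1$. If $h_t>\eps$ then $f_th_t\leq\mu h_t^2/\eps$, so such steps contribute at most $\mu/\eps$ in total.

For the other steps, put $\tilde h_t=h_t\one(h_t\leq\eps)$ and $N_t=\sum_{s<t}\tilde h_s(\omega_s-p)$. Let $T_0=0$, and let $T_{k+1}$ be the first time $t>T_k$ with $|N_t-N_{T_k}|\geq\eps$, or $T$ if there is none. Then $|N_{T_{k+1}}-N_{T_k}|\leq2\eps$. Since $\E\sum_k(N_{T_{k+1}}-N_{T_k})^2\leq1$, we also have
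\begin{equation}\label{eq:windows}
\E\,\#\{k:T_k<T\}\leq1+\eps^{-2}.
\end{equation}

Fix $k$ and condition on $\cF_{T_k}$, on the event $T_k<T$. Write $\E_k$ for the conditional expectation and $(S,Q)$ for the current state. Edges with both endpoints in $S$ play no further role, and we ignore them. Extend the configuration on $\Gamma\setminus Q$ to a percolation $\hat\omega$ on $\Pi\setminus Q$, using independent coins that the exploration never sees. Let $W$ be the number of vertices joined to $S$ in $\hat\omega$. For $t\geq T_k$ set
\[
\hat F_t=\E[W\mid\cF_t]=\Phi\bigl(S_t,\ \Pi\setminus(Q\cup(Q_t\cap\Gamma))\bigr).
\]
Then $\hat F_t\geq F_t$, with equality at $t=T_k$. The martingale $\hat F$ has increments $\hat f_t(\omega_t-p)$, where $\hat f_t\geq0$ is $\cF_t$-measurable and vanishes at forced steps.

Suppose that $I=1$ and that a vertex $v$ is joined to $S$ in $\hat\omega$. Choose an open path witnessing each of these two increasing events. Either the paths are edge-disjoint, or $v$ is joined to $X$ in $\hat\omega$. By the BK inequality, the conditional covariance of the two events is therefore at most $\P_\Pi(v\con X)$. Summing over $v$, and noting that $I$ is $\cF_T$-measurable, we obtain
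\begin{equation}\label{eq:hatpart}
\E_k\sum_{T_k\leq t<T_{k+1}}\sigma^2\hat f_t\tilde h_t\leq\E_k\sum_{t\geq T_k}\sigma^2\hat f_th_t=\operatorname{Cov}(W,I\mid\cF_{T_k})\leq\Phi(X,\Pi)\leq\mu .
\end{equation}

Next consider $R_t=F_t+A_t-A_{T_k}-\hat F_t$ for $t\geq T_k$. This martingale starts at zero, has increments $(f_t-\hat f_t)(\omega_t-p)$ at free steps, and satisfies $R_t\leq A_t-A_{T_k}$. Hence $\E_k|R_{T_{k+1}}|=2\E_kR_{T_{k+1}}^+\leq2\E_k[A_{T_{k+1}}-A_{T_k}]$, and so
\begin{equation}\label{eq:restpart}
\E_k\sum_{T_k\leq t<T_{k+1}}\sigma^2(f_t-\hat f_t)\tilde h_t=\E_k\bigl[R_{T_{k+1}}(N_{T_{k+1}}-N_{T_k})\bigr]\leq4\eps\,\E_k[A_{T_{k+1}}-A_{T_k}].
\end{equation}
Sum \eqref{eq:hatpart} and \eqref{eq:restpart} over $k$, using \eqref{eq:windows} and $\E A_T\leq F_0\leq\lambda$. Including the steps with $h_t>\eps$, we get
\[
\E\sum_t\sigma^2f_th_t\leq\mu\eps^{-1}+\mu(1+\eps^{-2})+4\eps\lambda\leq7\mu^{1/3}\lambda^{2/3}. \qedhere
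\]
\end{proof}

Our last lemma bounds the effect of deleting the edges tested by an exploration of small potential.

\begin{lem}\label{lem:drop}
Consider a $\Gamma$-exploration. Let $Z$ be a set of vertices that is disjoint from $S_0$ and touches no edge of $\Gamma$, and let $\Theta\subseteq E\setminus Q_0$. Let $\mu>0$, and let $T$ be the first time at which $\Phi(S_t,E\setminus Q_t)\geq\mu$ or the exploration has finished. Put $\Theta_t=\Theta\setminus\{e_s:s<t\}$. Then
\[
\E\Bigl[|S_\infty|\bigl(\Phi(Z,\Theta)-\Phi(Z,\Theta_T)\bigr)\Bigr]\leq3\ell\mu U_0 .
\]
\end{lem}

\begin{proof}
The variable $b_t=\one(t<T)(\Phi(Z,\Theta_t)-\Phi(Z,\Theta_{t+1}))$ is nonnegative and $\cF_t$-measurable. By Lemma~\ref{lem:basic}(ii), it suffices to show that $\E[\sum_{t\geq s}b_t\mid\cF_s]\leq\mu$ on $\{s<T\}$.

Condition on $\cF_s$. Let $\hat\omega$ be a percolation on $E\setminus Q_s$ that agrees with the explored configuration on the untested edges of $\Gamma\setminus Q_s$ and uses independent coins elsewhere. Let $\hat K$ be the set of vertices joined to $S_s$ by $\hat\omega$-open paths avoiding $Z$. Then $S_\infty\subseteq\hat K$, and the conditional mean of $|\hat K|$ is at most $\Phi(S_s,E\setminus Q_s)<\mu$. Let $\hat\Theta$ be the set of edges of $\Theta_s$ that do not touch $\hat K$. Every tested edge touches $\hat K$, so
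\[
\sum_{t\geq s}b_t\leq\Phi(Z,\Theta_s)-\Phi(Z,\hat\Theta).
\]
Given $\hat K$, the edges of $\hat\Theta$ are still independent Bernoulli$(p)$ in $\hat\omega$. So the conditional mean of the right side is the expected number of vertices that are joined to $Z$ by an $\hat\omega$-open path in $\Theta_s$, but not by one in $\hat\Theta$. For any such vertex, a path of the first kind, stopped on reaching $Z$, must meet $\hat K$. The vertex therefore lies in $\hat K$, and the claim follows.
\end{proof}

\subsection{The triangle inequality}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
Set
\[
M=(1000\ell)^3,\qquad\lambda_j=2^jM\bchi,\qquad J=\lceil\log_2(8\bchi)\rceil,
\]
so that $J+1\leq5\ell$ and $\lambda_J\geq8\bchi^2$. Let $\mathcal D$ be the event that $x$, $y$ and $z$ lie in three distinct clusters.

\medskip\noindent\emph{Step 1: exploring in stages.}
Consider the exploration from $x$. Let $s_0=0$. For $j\geq1$, let $s_j$ be the first time at which this exploration has finished or its state $(S,Q)$ satisfies $\Phi(S,E\setminus Q)\geq2^j\bchi$. Let $X_j$ be its vertex set at time $s_j$, and let $E^x_j$ be the set of edges it tests before that time. Since a step raises the potential by at most $\bchi$,
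\begin{equation}\label{eq:Xlevel}
\Phi(X_j,E\setminus E^x_j)\leq2^{j+1}\bchi=2\lambda_j/M .
\end{equation}
Define $E^y_j$ in the same way, and put $\Pi_j=E\setminus(E^x_j\cup E^y_j)$. Thus $E=\Pi_0\supseteq\Pi_1\supseteq\cdots$.

From now on, $(S_t,Q_t)$, $e_t$ and $w_t$ refer to the exploration from $z$. We divide it into stages $j=0,\dots,J$, and during stage $j$ we compute $F_t$ and $f_t$ with $\Pi=\Pi_j$. Stage $j$ begins at time $t_{j-1}$, where $t_{-1}=0$. It ends at the first time $t_j\geq t_{j-1}$ at which the exploration has finished or $F\geq\lambda_j$. By induction, $F\leq\lambda_j$ at the beginning of stage $j$ and $F\leq\lambda_j+\bchi\leq\lambda_{j+1}$ at its end.

We record two kinds of loss. The loss from running into $K_x$ in stage $j$ is
\[
a^x_j=\sum_{t_{j-1}\leq t<t_j}pf_t\one(w_t\in K_x),
\]
and $a^y_j$ is defined likewise. For $j\geq1$, the potential also drops at time $t_{j-1}$, when $\Pi_{j-1}$ is replaced by $\Pi_j$. We make this replacement by deleting first $E^x_j$ and then $E^y_j$, and call the two drops $b^x_j$ and $b^y_j$. Set $b^x_0=b^y_0=0$.

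For $j\geq1$, let $\mathcal A_j$ be the event that the exploration from $z$ has not finished at time $t_{j-1}$. Off $\mathcal A_j$, every edge leaving $S_{t_{j-1}}$ is in $Q_{t_{j-1}}$, so all four losses of stage $j$ vanish. Suppose that $\Pi_0,\dots,\Pi_{j-1}$ are held fixed and the staged procedure is applied to a $\Gamma$-exploration from $z$, where $\Gamma\subseteq\Pi_{j-1}$. Changes of stage only lower $F$, so it is a supermartingale started at $\chi_z$. Under any such law, therefore,
\begin{equation}\label{eq:active}
\P(\mathcal A_j)\leq\chi_z/\lambda_{j-1}=2\chi_z/\lambda_j .
\end{equation}

\medskip\noindent\emph{Step 2: accounting for $\chi_z$.}
Let $\mathcal G$ be generated by $K_x$, $K_y$ and the states of the edges touching them. The event $\mathcal D$ and the sets $\Pi_j$ are $\mathcal G$-measurable. On $\mathcal D$, given $\mathcal G$, the exploration from $z$ is a $\Gamma$-exploration, where $\Gamma\subseteq\Pi_J$ is the set of edges not touching $K_x\cup K_y$. Its forced steps are those with $w_t\in K_x\cup K_y$. Writing $F_{\rm end}$ for the potential at the end of stage $J$, we get from \eqref{eq:increment} that
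\[
\chi_z=\E\Bigl[F_{\rm end}+\sum_{j=0}^J(a^x_j+a^y_j+b^x_j+b^y_j)\Bigm|\mathcal G\Bigr]\qquad\text{on }\mathcal D .
\]
Either $F_{\rm end}=|K_z|$ or $F_{\rm end}\geq\lambda_J$, so $F_{\rm end}\leq|K_z|+F_{\rm end}^2/\lambda_J$. The proof of Lemma~\ref{lem:basic}(i) is unaffected by the drops between stages, and gives $\E[F_{\rm end}^2\mid\mathcal G]\leq2\bchi^2\chi_z\leq\lambda_J\chi_z/4$. Hence
\begin{equation}\label{eq:account}
\tfrac34\chi_z\leq\E\Bigl[|K_z|+\sum_{j=0}^J(a^x_j+a^y_j+b^x_j+b^y_j)\Bigm|\mathcal G\Bigr]\qquad\text{on }\mathcal D .
\end{equation}

In the next two steps we condition only on $K_y$ and the states of the edges touching it, on the event $x,z\notin K_y$. This fixes all the sets $E^y_i$. Write $\E^y$ for the conditional expectation and $\Gamma^y$ for the set of edges not touching $K_y$, and put
\[
\psi_x=\Phi(\{x\},\Gamma^y),\qquad\psi_z=\Phi(\{z\},\Gamma^y),\qquad\Gamma_j=\Gamma^y\setminus E^x_j\subseteq\Pi_j .
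\]
The exploration from $x$ is now a $\Gamma^y$-exploration. Its potential with $\Pi=E$ is a supermartingale started at $\chi_x\leq\bchi$, so it is unfinished at time $s_j$ with probability at most $2^{-j}$.

Suppose we condition further on the exploration from $x$ up to time $s_j$. The edges of $\Gamma_j$ are then independent Bernoulli$(p)$, and $K_x$ is the set of vertices joined to $X_j$ by open paths in $\Gamma_j$. In particular,
\begin{equation}\label{eq:meanX}
\E^y\,\Phi(X_j,\Gamma_j)=\psi_x .
\end{equation}
On the event $\{x\ncon z\}$, every edge outside $\Gamma_j$ that is tested by the exploration from $z$ is closed. So, in computing quantities supported on this event, we may replace that exploration by the $\Gamma_j$-exploration from $z$. Its stages $0,\dots,j$ use only the sets $\Pi_0,\dots,\Pi_j$, which the conditioning has fixed.

\medskip\noindent\emph{Step 3: losses within a stage.}
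We claim that for $0\leq j\leq J$,
\begin{equation}\label{eq:a}
\E^y\bigl[|K_x|\,a^x_j\,\one(x\ncon z)\bigr]\leq5\ell M\bchi\,\psi_z+18M^{-1/3}\chi_z\psi_x .
\end{equation}
Condition on the exploration from $x$ up to time $s_j$, and write $\E'$ for the resulting expectation. If that exploration has finished, then every edge leaving $K_x$ lies outside $\Pi_j$, and so $a^x_j=0$ on $\{x\ncon z\}$. Suppose it has not finished, and work with the $\Gamma_j$-exploration from $z$.

On $\{x\ncon z\}$, a step contributing to $a^x_j$ tests an edge of $\Pi_j$ from $K_z$ to $K_x$. Such an edge lies in $\Gamma_j$ and is closed. Conditioning on $\cF_t$ and on $e_t$ being closed, we find that
\[
\E'\bigl[|K_x|\,a^x_j\,\one(x\ncon z)\bigr]=\E'\sum_{t_{j-1}\leq t<t_j}\sigma^2f_tY_t,
\]
where
\[
Y_t=\one(e_t\in\Gamma_j)\,\E_{\Gamma_j\setminus(Q_t\cup\{e_t\})}\bigl[|K_{X_j}|\,\one(w_t\con X_j,\ S_t\ncon X_j)\bigr].
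\]
Let $u_t$ and $h_t$ be as in Lemmas~\ref{lem:fu} and~\ref{lem:fh}, with $\Gamma=\Gamma_j$ and $X=X_j$. In the definition of $Y_t$, split $K_{X_j}$ into $K_{w_t}$ and $K'=K_{X_j}\setminus K_{w_t}$. The first part contributes at most $u_t$. The second is empty if $j=0$, since $X_0=\{x\}$. If $j\geq1$, condition on $K_{w_t}$, on the event that it meets $X_j$ and avoids $S_t$. Then $K'$ is the cluster of $X_j\setminus K_{w_t}$ in percolation on the remaining edges not touching $K_{w_t}$. Its size is increasing and has mean at most $\Phi(X_j,\Gamma_j)$, while the event that it avoids $S_t$ is decreasing. Harris's inequality now gives
\[
Y_t\leq u_t+\one(j\geq1)\,\Phi(X_j,\Gamma_j)\,h_t .
\]

We apply Lemma~\ref{lem:fu} from time $t_{j-1}$, with $\Pi=\Pi_j$ and $\lambda=\lambda_j$. Since $\E'U_{t_{j-1}}=\Phi(\{z\},\Gamma_j)\leq\psi_z$, it yields
\[
\E'\sum_{t_{j-1}\leq t<t_j}\sigma^2f_tu_t\leq5\ell\lambda_j\psi_z .
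\]
For $j\geq1$ we apply Lemma~\ref{lem:fh} from time $t_{j-1}$ on the event $\mathcal A_j$, with $\lambda=\lambda_j$ and $\mu=2\lambda_j/M$, as \eqref{eq:Xlevel} permits. Together with \eqref{eq:active}, it yields
\[
\E'\sum_{t_{j-1}\leq t<t_j}\sigma^2f_th_t\leq\frac{2\chi_z}{\lambda_j}\cdot7\Bigl(\frac2M\Bigr)^{1/3}\lambda_j\leq18M^{-1/3}\chi_z .
\]
Finally we average over the exploration from $x$. For the first bound we use that it is unfinished at time $s_j$ with probability at most $2^{-j}$, and that $2^{-j}\lambda_j=M\bchi$. For the second we use \eqref{eq:meanX}. This proves \eqref{eq:a}.

\medskip\noindent\emph{Step 4: losses between stages.}
We claim that for $1\leq j\leq J$,
\begin{equation}\label{eq:b}
\E^y\bigl[|K_x|\,b^x_j\,\one(x\ncon z)\bigr]\leq6\ell M^{-1}\chi_z\psi_x .
\end{equation}
Condition on the exploration from $x$ up to time $s_{j-1}$. Then run the $\Gamma_{j-1}$-exploration from $z$ up to time $t_{j-1}$, and condition on it too. Let $(Z,Q)$ be its state at that time. Only the event $\mathcal A_j\cap\{Z\cap X_{j-1}=\emptyset\}$ contributes to \eqref{eq:b}, so suppose it occurs.

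Let $\Gamma$ be the set of edges of $\Gamma_{j-1}$ not touching $Z$. None of these has been tested. On $\{x\ncon z\}$, the rest of the exploration from $x$ coincides with the $\Gamma$-exploration from its current state, and
\[
b^x_j=\Phi(Z,\Theta)-\Phi(Z,\Theta\setminus E^x_j),\qquad\text{where }\Theta=E\setminus(E^x_{j-1}\cup E^y_{j-1}\cup Q).
\]
Lemma~\ref{lem:drop}, with $\mu=2^j\bchi=\lambda_j/M$, bounds the conditional mean of $|K_x|b^x_j\one(x\ncon z)$ by $3\ell(\lambda_j/M)\Phi(X_{j-1},\Gamma_{j-1})$. Averaging with \eqref{eq:active} and then with \eqref{eq:meanX} proves \eqref{eq:b}.

The argument is unchanged if $E^y_{j-1}$ is replaced by $E^y_j$ in the definition of $\Theta$, so the order of the two deletions does not matter. Hence both \eqref{eq:a} and \eqref{eq:b} hold with $x$ and $y$ interchanged.

\medskip\noindent\emph{Step 5: conclusion.}
Write $D'=D(x,z)+D(z,y)$. Separating the cases $z\in K_x$ and $z\in K_y$ gives the first of the following bounds, and conditioning on $K_y$ and $K_z$ gives the second:
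\[
D(x,y)\leq\E\bigl[|K_x||K_y|\one_{\mathcal D}\bigr]+D',\qquad\E\bigl[|K_x||K_y||K_z|\one_{\mathcal D}\bigr]\leq\bchi D' .
\]
We also have $\E[|K_y|\psi_v\one(x,z\notin K_y)]\leq D(v,y)$ for $v\in\{x,z\}$. Multiply \eqref{eq:account} by $|K_x||K_y|\one_{\mathcal D}$ and take expectations. Applying \eqref{eq:a}, \eqref{eq:b} and their counterparts for $y$, we obtain
\[
\tfrac34\chi_zD(x,y)\leq2\bchi D'+(J+1)\Bigl[5\ell M\bchi D'+2\bigl(18M^{-1/3}+6\ell M^{-1}\bigr)\chi_zD(x,y)\Bigr].
\]
Since $J+1\leq5\ell$ and $M=(1000\ell)^3$, the coefficient of $\chi_zD(x,y)$ on the right is less than $1/4$. Therefore
\[
\chi_zD(x,y)\leq(4+50\ell^2M)\,\bchi D'\leq10^{11}\ell^5\,\bchi D'. \qedhere
\]
\end{proof}

\end{document}
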